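# The multiple cover formula for K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the multiple cover formula of Oberdieck and Pandharipande for the reduced Gromov–Witten theory of K3 surfaces, in every genus and divisibility and for all insertions. We prove it as an identity in $H^*(\overline M_{g,n})$, and show that all reduced Gromov–Witten classes of K3 surfaces are tautological. The proof adapts Oberdieck's modular induction on divisibility for Enriques surfaces. The new geometric input is a reduced degeneration formula for an average of classes of different divisibilities.

## 1. Introduction

Let $S$ be a complex projective K3 surface and $\beta\in H^2(S,\mathbb Z)$ a nonzero effective class. For $2g-2+n>0$, let $\rho$ be the forgetful map to $\overline M_{g,n}$ and put
$$\Omega_{g,\beta}(\gamma_1,\dots,\gamma_n)=\rho_*\Big(\prod_i \mathrm{ev}_i^*\gamma_i\cap[\overline M_{g,n}(S,\beta)]^{\rm red}\Big)\in H^*(\overline M_{g,n}).$$
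We write $\deg$ for complex degree and $\mathsf p$ for the point class.

For each positive integer $k\mid\beta$, choose a K3 surface $S_k$ and an isometry $\varphi_k:H^2(S,\mathbb C)\to H^2(S_k,\mathbb C)$ such that $\varphi_k(\beta/k)$ is primitive and effective. Extend it by $\varphi_k(1)=1$ and $\varphi_k(\mathsf p)=\mathsf p$. Terms with $(\beta/k)^2<-2$ are read as zero.

**Theorem A.** For all $\beta$, all stable $(g,n)$ and all homogeneous $\gamma_i\in H^*(S)$,
$$\Omega_{g,\beta}(\gamma_1,\dots,\gamma_n)=\sum_{k\mid\beta}k^{2g-3+\sum_i\deg\gamma_i}\;\Omega_{g,\varphi_k(\beta/k)}(\varphi_k\gamma_1,\dots,\varphi_k\gamma_n).$$

**Theorem B.** Every class $\Omega_{g,\beta}(\gamma_1,\dots,\gamma_n)$ lies in the tautological ring $RH^*(\overline M_{g,n})$.

**Corollary C** (Conjecture C2 of [OP1]). For all $g,n,\beta$, the reduced descendent invariants satisfy
$$\Big\langle\prod_i\tau_{a_i}(\gamma_i)\Big\rangle^S_{g,\beta}=\sum_{k\mid\beta}k^{2g-3+\sum_i\deg\gamma_i}\Big\langle\prod_i\tau_{a_i}(\varphi_k\gamma_i)\Big\rangle^{S_k}_{g,\varphi_k(\beta/k)}.$$

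The primitive invariants are computed in [MPT], so this determines the whole reduced descendent theory.

### Previous results

- The formula was known in genus 0 by Klemm–Maulik–Pandharipande–Scheidegger [KMPS], and for $\lambda_g$-integrals by Pandharipande–Thomas [PT].
- In divisibility two, Bae–Buelles [BB] proved low-genus cases, as well as the predicted quasimodularity and holomorphic anomaly equation.
- The strongest result I know is due to Oberdieck–Pandharipande [OP2]. They prove the formula for the integrals $\langle\tau_0(\mathsf p)^j\lambda_{g-j}\rangle_{g,\beta}$. They also derive Corollary C from a *conjectural* GW/PT correspondence for families of relative threefolds. Theorem A is stated there as a further conjecture.
- Buelles [Bu] proved Theorem B for primitive $\beta$ and tautological insertions.
- Blomme–Carocci [BC] proved multiple cover formulas for abelian surfaces. An approach to K3 surfaces by their method is proposed in [BCU].

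Thus we remove the hypothesis of [OP2] for K3 surfaces, and we strengthen its conclusion from numbers to cohomology classes.

By implications proved in [BB], Corollary C gives the quasimodularity conjecture of [MPT, §7.5] and the holomorphic anomaly equation of [BB] in every divisibility. By [OP2], it gives the primary GW/PT correspondence for $(S\times\mathbb P^1,S_0\cup S_\infty)$ in all curve classes.

### Method

The key idea comes from Oberdieck's proof of the Klemm–Mariño formula [O]. Suppose that invariants depend only on the square and the divisibility of a class. Suppose also that their generating series in degree $m$ over the base of an elliptic fibration is modular. By induction on $m$, the difference between this series and the predicted Hecke transform is a series in $q^m$. Modularity then forces it to vanish.

For K3 surfaces the usual series has level $m$, and a form of level $m$ can be a nonzero series in $q^m$. We therefore average over the vanishing cycles of a degeneration $S\rightsquigarrow R\cup_ER$ into two rational elliptic surfaces. The average satisfies a degeneration formula (§6) and has level one (§§5, 7).

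Several other ideas are borrowed:

- The torsion points in §6 are related to the correlated invariants of [BC].
- The treatment of vanishing cohomology in §4 follows [ABPZ].
- Section 5 is a cycle-valued variant of a numerical theorem of Oberdieck–Pixton [OPx2]. It uses Teleman's theorem in the spirit of [MRS], and a triangular induction modelled on [MP1].

## 2. Conventions and quoted results

Cohomology has complex coefficients unless indicated otherwise. If $(g,n)$ is unstable, $\overline M_{g,n}$ means a point, and pushforward to it means taking the degree. Tautological classes are preserved by products, and by pushforward and pullback along gluing and forgetful maps.

Besides the usual axioms of Gromov–Witten theory, we use the following results.

**(K1) Deformation invariance.** By deformation invariance and the Torelli theorem, $\Omega_{g,\beta}$ is invariant under integral isometries $H^2(S)\to H^2(S')$ that preserve the orientation of positive 3-planes and send $\beta$ to an effective class. Effective classes with the same square and divisibility are related by such an isometry. If $\beta$ has divisibility $r$ and $(\beta/r)^2<-2$, then $\Omega_{g,\beta}=0$. See [BL, MP2].

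**(K2) Splitting** [MPT, §7], [OP2, §3]. For the nonseparating gluing map $\iota$, we have $\iota^*\Omega_{g+1,\beta}(\gamma)=\Omega_{g,\beta}(\gamma,\Delta_S)$. Along a separating node, one side carries the reduced class in degree $\beta$ and the other carries the ordinary virtual class in degree 0.

**(K3) Transverse families** [MP2], [KT, §2]. Suppose a one-parameter family of K3 surfaces meets the Noether–Lefschetz locus of $\beta$ in a single reduced point. Then the virtual class of the family of stable maps of class $\beta$ is the reduced class of that fibre.

**(D) Degeneration** [Li], [AF]. Consider a projective simple degeneration with parameter $s$ and special fibre $Y'\cup_EY''$. The stack $\mathcal M$ of stable maps of bounded degree to the expanded fibres is proper over the base. Its virtual class restricts to the usual one for $s\ne0$, and
$$0^![\mathcal M]^{\rm vir}=\sum_\Gamma\frac{\mu_1\cdots\mu_\ell}{\ell!}\,\mathrm{gl}_*\,\Delta_{E^\ell}^![M_\Gamma]^{\rm vir}.$$
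Here $\Gamma$ runs over connected bipartite graphs with $\ell$ numbered edges of weights $\mu_j$, whose vertices carry genera, curve classes and markings. The space $M_\Gamma$ parametrizes pairs of relative maps to $(Y',E)$ and $(Y'',E)$ of this type. Its Gromov–Witten classes are products over the vertices.

We also use the standard family form of (D), in which the degeneration depends on a point of a smooth curve $T$ and the obstruction theories are taken relative to $T$. The proof is the same. It consists of a divisor relation on the stack of expansions, which pulls back to the product with $T$, and a comparison of relative obstruction theories by the normalization sequence of the domain curve.

**(T) Reconstruction** [T, Theorem 1]. A semisimple cohomological field theory (CohFT) with flat unit, homogeneous for a given Euler vector, is determined by its genus 0 correlators. Its classes are tautological. By [Ba], the big quantum cohomology of a blow-up of $\mathbb P^2$ at points is generically semisimple.

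**(BL) Section classes** [BL, Theorem 1.2]. For a section $\sigma$ of a general rational elliptic surface with fibre class $F$, the genus 0 invariants satisfy $\sum_jN_{\sigma+jF}\,q^j=\prod_{j\ge1}(1-q^j)^{-12}$.

**(C) Curves.**

- For an elliptic curve $E$, the generating series of genus $g$ Gromov–Witten classes with insertions $\delta_i$ is a quasimodular form of weight $2g-2+\sum\deg_{\mathbb R}\delta_i$ [OPx1, Corollary 1]. Its coefficients are tautological [J].
- The descendent classes of $(\mathbb P^1,\infty)$ are tautological [FP]. In genus 0, $\langle\tau_{a-1}(\mathrm{pt})\mid(a)\rangle=1/a!$ [OkP].
- The classes of $(\mathbb P^1\times E,\infty\times E)$ are products of those of the two factors [LQ]. The descendents may be placed on the $\mathbb P^1$ factor, since $E$ contains no rational curves.

## 3. Quotients of quasimodular forms

Let $K=\mathbb C(E_2,E_4,E_6,\eta^{12})\subset\mathbb C((q^{1/2}))$, with generators of weights $2,4,6,6$. The grading gives automorphisms $\sigma_z$ of $K$ for $z\in\mathbb C^*$. Put
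$$K_\kappa=\{f\in K:\ \sigma_zf=z^\kappa f\ \text{ for all }z\}.$$
We have $K=K'\oplus\eta^{12}K'$ with $K'=\mathbb C(E_2,E_4,E_6)$. Hence every $f\in K_\kappa\cap\mathbb C((q))$ is a quotient $a/b$ of homogeneous quasimodular forms for $SL_2(\mathbb Z)$ whose weights differ by $\kappa$.

The first lemma is our version of the vanishing lemma in [O, §2].

**Lemma 3.1.** If $m\ge2$ and $\kappa\ne0$, then $K_\kappa\cap\mathbb C((q^m))=0$.

*Proof.* Suppose $f=a/b$ is a nonzero element. Let $\hat a,\hat b$ be the almost holomorphic completions of $a,b$. Let
$$G=\{\gamma\in SL_2(\mathbb R):(\hat a|\gamma)\,\hat b=\hat a\,(\hat b|\gamma)\}.$$
This is the stabilizer of $\hat a/\hat b$ in weight $\kappa$. It is a closed subgroup containing $SL_2(\mathbb Z)$.

Put $\gamma_m=\left(\begin{smallmatrix}1&1/m\\0&1\end{smallmatrix}\right)$. The function $(\hat a|\gamma_m)\hat b-\hat a(\hat b|\gamma_m)$ is an almost holomorphic modular form for a congruence subgroup. Its holomorphic part vanishes because $f(\tau+1/m)=f(\tau)$. It is therefore zero [KZ], so $\gamma_m\in G$.

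The element $\gamma_m\left(\begin{smallmatrix}1&0\\-1&1\end{smallmatrix}\right)\in G$ has trace $2-1/m$, which is not an algebraic integer. It is thus elliptic of infinite order, and $\dim G>0$. Since $SL_2(\mathbb Z)$ acts irreducibly on $\mathfrak{sl}_2$, we get $G=SL_2(\mathbb R)$.

Choose $\tau_0$ with $\hat a(\tau_0)\hat b(\tau_0)\ne0$. Invariance under the stabilizer of $\tau_0$ gives $e^{i\kappa\vartheta}=1$ for all real $\vartheta$, a contradiction. ∎

**Lemma 3.2.** The Hecke operator
$$T_m\Big(\sum_jc(j)q^j\Big)=\sum_{k\mid m}k^{\kappa-1}\sum_jc(mj/k)\,q^{kj}$$
preserves $K_\kappa\cap\mathbb C((q))$.

*Proof.* Consider the triples $\gamma=(k,l,j)$ with $kl=m$ and $0\le j<l$. For $x$ of weight $w$, put $x_\gamma(\tau)=k^wx((k\tau+j)/l)$. The map $x\mapsto x_\gamma$ is multiplicative, and $\sum_\gamma x_\gamma=mT_mx$, with $T_m$ taken in weight $w$.

Write $f=a/b$ and give a variable $y$ the weight $-\kappa$. Hecke operators preserve quasimodular forms and their weights. So the power sums $\sum_\gamma(b_\gamma+ya_\gamma)^i$ are homogeneous elements of $\mathbb C[E_2,E_4,E_6,y]$. By Newton's identities, so is $\prod_\gamma(b_\gamma+ya_\gamma)$. The ratio of its $y^1$ and $y^0$ coefficients is $\sum_\gamma a_\gamma/b_\gamma=mT_mf$. ∎

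## 4. Reduction to three insertions

Let $V=H^2(S,\mathbb C)$, and let $O(V)_\beta$ be the stabilizer of $\beta$.

The integral isometries in (K1) that fix $\beta$ are Zariski dense in $O(V)_\beta$. Indeed, Borel's density theorem gives the identity component, which is $SO_{21}$, or $\mathbb C^{20}\rtimes SO_{20}$ if $\beta^2=0$. A reflection in a $(-2)$-vector orthogonal to $\beta$ gives the other component.

Hence $\Omega_{g,\beta}$ is $O(V)_\beta$-invariant. In particular, the right side of Theorem A is independent of the choices of $\varphi_k$.

**Lemma 4.1.** Let $\Theta$ be an $O(V)_\beta$-invariant multilinear form on $V^c$ whose traces in all pairs of arguments vanish. Suppose $\Theta(x,\dots,x)=0$ for some $x$ with $x^2=0$ and $x\cdot\beta=1$. Then $\Theta=0$.

*Proof.* Let $Z=\{v\in V:v^2=\beta^2\}$. By Witt's theorem, $\varphi\beta\mapsto\varphi\Theta$ defines an equivariant morphism $Z\setminus\{0\}\to(V^*)^{\otimes c}$. It extends to $Z$ by normality. By reductivity it lifts to an equivariant polynomial map on $V$.

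Weyl's first fundamental theorem now gives
$$\Theta(v_1,\dots,v_c)=\theta_0\prod_i(\beta\cdot v_i)+\Theta',$$
where every term of $\Theta'$ has a factor $v_i\cdot v_j$. Evaluating at $x$ gives $\theta_0=0$. For the Hermitian product defined by an orthonormal basis of $V$, a tensor with a factor $v_i\cdot v_j$ is orthogonal to all traceless tensors. So $\Theta$ is orthogonal to itself. ∎

Fix a stable pair $(g,n)$ and divide the markings into three sets, of sizes $n-c-e$, $c$ and $e$. For $\beta$ of square $2h$ and divisibility $r$, define
$$A(h,r)=\Omega_{g,\beta}(1^{n-c-e},x^c,\mathsf p^e),\qquad x^2=0,\quad x\cdot\beta=1,$$
where exponents denote repeated insertions. By (K1) and Witt's theorem, this depends only on $(h,r)$. Setting $A(h,r)=0$ for $h<-r^2$, we obtain a function on all pairs with $r^2\mid h$.

**Proposition 4.2.** Theorems A and B follow if, for all these choices, $A(h,1)$ is tautological and
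$$A(h,r)=\sum_{k\mid r}k^{2g-3+2e}A(h/k^2,1).\tag{1}$$

*Proof.* We may assume that each insertion is $1$, $\mathsf p$ or an element of $V$. We induct on the number $c$ of insertions from $V$, for all $(g,n)$ at once. Let $\Theta_g$ be the difference of the two sides of Theorem A. It is $O(V)_\beta$-invariant.

We have $\varphi_kx\cdot\varphi_k(\beta/k)=1/k$. So (1) says exactly that $\Theta_g$ vanishes when all $c$ insertions equal $x$.

By (K2), the trace of $\Theta_g$ in two of these $c$ arguments is
$$\iota^*\Theta_{g+1}(\dots)-\Theta_g(\dots,1,\mathsf p)-\Theta_g(\dots,\mathsf p,1).$$
The exponents of $k$ agree here, because removing a diagonal and raising the genus by one preserves $2g-3+\sum\deg\gamma_i$. Each of the three terms has $c-2$ insertions from $V$, so it vanishes by induction. Lemma 4.1 gives $\Theta_g=0$.

For Theorem B, apply the same induction to $\Omega_{g,\beta}$ modulo $RH^*$. ∎

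## 5. The rational elliptic surface

Let $R$ be the blow-up of $\mathbb P^2$ at the base points of a general pencil of cubics. Let $e_1,\dots,e_9$ be the exceptional classes, $F=-K_R$ the fibre class, and $E$ a smooth fibre. Put
$$W=e_9+\tfrac12F,\qquad \Lambda=\langle e_9,F\rangle^\perp\cong E_8(-1),\qquad\epsilon=e_1-e_2\in\Lambda.$$
Then $W^2=F^2=0$ and $W\cdot F=1$. The class $e_9+2F$ is ample, so only finitely many effective classes have given $F$-degree and bounded $W$-degree.

Define weights on $H^*(R)$ and $H^*(E)$ by
$$w(1)=w(F)=0,\qquad w(\Lambda)=1,\qquad w(W)=w(\mathsf p)=2,\qquad w(H^i(E))=i.$$
Cup product, restriction to $E$ and pushforward from $E$ respect these weights. The diagonals of $R$ and $E$ both have weight 2.

The *degree $m$ series* of a Gromov–Witten class of $R$ or $(R,E)$ is its sum over all $\beta$ with $F\cdot\beta=m$, weighted by $q^{W\cdot\beta}$. A series *has weight $\kappa$* if it lies in $RH^*(\overline M_{g,n})\otimes K_\kappa$. It is *good* if it has weight $2g-2+\sum w(\gamma)$, where the sum is over all its insertions, taken to be $w$-homogeneous.

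A connected graph of total genus $g$ with $\ell$ edges satisfies
$$\sum_v(2g_v-2)+2\ell=2g-2.\tag{2}$$
So gluing good series along diagonals produces a good series.

**Lemma 5.1.** All series of genus 0 descendent invariants of $R$ are good.

*Proof.* If $\beta\neq0$ and $F\cdot\beta=0$, the genus 0 virtual class vanishes, because $\overline M_{0,0}(R,\beta)$ has virtual dimension $-1$. So in degree $m=0$ only classical integrals occur, and these are good.

For $m=F\cdot\beta>0$, put $N_\beta=\langle\mathsf p^{m-1}\rangle_{0,\beta}$. Give the linear function $\beta\mapsto D\cdot\beta$ the weight $w(D)$. By the divisor equation, the claim for primary invariants is that
$$\sum_{F\cdot\beta=m}P(\beta)N_\beta\, q^{W\cdot\beta}\in K_{2m-4+w(P)}\tag{3}$$
for every polynomial $P$ that is homogeneous for $w$.

Let $m=1$. The sections are indexed by their components $\alpha\in\Lambda$, and have $W$-degree $-(1+\alpha^2)/2$. For $P$ depending only on $\alpha$, (BL) shows that the series is
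$$\eta^{-12}\sum_{\alpha\in\Lambda}P(\alpha)q^{-\alpha^2/2}.$$
The theta series here is quasimodular of weight $4+\deg P$, as one sees by decomposing $P$ into harmonic polynomials times powers of $\alpha^2$. A factor $W\cdot\beta$ acts as $q\,d/dq$ and raises the weight by 2. This proves (3) for $m=1$.

For $m\ge2$, the WDVV equation for $(F,F,\epsilon,\epsilon)$ reads
$$-2m^2N_\beta=\sum_{\beta_1+\beta_2=\beta}\binom{m-2}{m_1-1}N_{\beta_1}N_{\beta_2}\,(\beta_1\cdot\beta_2)\Big(m_1m_2(\epsilon\cdot\beta_1)(\epsilon\cdot\beta_2)-m_1^2(\epsilon\cdot\beta_2)^2\Big),$$
where $m_i=F\cdot\beta_i>0$. The polynomial in $(\beta_1,\beta_2)$ on the right has weight 4, and $(2m_1-4)+(2m_2-4)+4=2m-4$. So (3) follows by induction.

Descendents are removed by the topological recursion relation. When there are fewer than three markings, we first add markings by the divisor equation for $F$. Both operations preserve goodness. ∎

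**Proposition 5.2.** For stable $(g,n)$, all series of descendent classes of $R$ are good.

*Proof.* Choose a rational basis $T_a$ of $H^*(R)$ that is homogeneous for both $\deg$ and $w$. Put $t=\sum t_aT_a$ and $\mathbb L=\mathbb C((q^{1/2}))$. Let $\Omega^R$ denote the Gromov–Witten classes of $R$, and let $\pi_j$ forget the last $j$ markings. Consider the CohFT
$$\mathcal C_{g,n}(v_1,\dots,v_n)=\sum_{\beta,j}\frac{Q^{F\cdot\beta}q^{W\cdot\beta}}{j!}\,\pi_{j*}\Omega^R_{g,\beta}(v_1,\dots,v_n,t,\dots,t),$$
which has coefficients in $\mathbb L[[Q,t]]$. It has a flat unit. By the dimension formula, it is homogeneous for the Euler vector $\mathcal E=F+\sum(1-\deg T_a)t_aT_a$:
$$\Big(\deg-\sum_i\deg v_i\Big)\mathcal C_{g,n}(v)+\pi_{1*}\mathcal C_{g,n+1}(v,\mathcal E)=(2g-2)\,\mathcal C_{g,n}(v).\tag{4}$$

*Semisimplicity.* The discriminant of the trace form of big quantum cohomology is nonzero by [Ba]. It stays nonzero under our specialization of the Novikov variables. Indeed, the finitely many $\beta$ contributing to a given monomial in $Q$ and $q$ come with linearly independent exponentials in the divisor coordinates of $t$.

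So $\mathcal C$ is semisimple over an algebraic closure $\Bbbk$ of $\operatorname{Frac}\mathbb L[[Q,t]]$. As an abstract field $\Bbbk$ is isomorphic to $\mathbb C$, so (T) applies. In particular, $\mathcal C$ is tautological. Below, field automorphisms act on coefficients with respect to rational bases of cohomology.

*Field of definition.* By Lemma 5.1, the genus 0 correlators lie in $K[[Q,t]]$. So do the coordinates of $\mathcal E$. By (T), every automorphism of $\Bbbk$ over $\operatorname{Frac}K[[Q,t]]$ therefore fixes $\mathcal C$. Hence each coefficient $y$ of $\mathcal C$ satisfies $by=a$ for some $a,b\in K[[Q,t]]$ with $b\ne0$.

Apply a $K$-linear projection $\mathrm{pr}:\mathbb L\to K$ coefficientwise. This gives $b\,\mathrm{pr}(y)=a$, so $y=\mathrm{pr}(y)\in K[[Q,t]]$.

*Weights.* Extend $\sigma_z$ to $K[[Q,t]]$ by $Q\mapsto Q$ and $t_a\mapsto z^{-w(T_a)}t_a$. On basis vectors put
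$$\widetilde{\mathcal C}_{g,n}(v)=z^{-(2g-2)-\sum w(v_i)}\,\sigma_z\mathcal C_{g,n}(v).$$
By (2), this is a CohFT with the same metric and unit. It satisfies (4) with the same $\mathcal E$, because $w(F)=0$. By Lemma 5.1 it has the same genus 0 correlators as $\mathcal C$. So $\widetilde{\mathcal C}=\mathcal C$ by (T). Setting $t=0$ proves the proposition for primary classes.

*Descendents.* The class $\psi_i-\rho^*\psi_i$ is the virtual divisor on which marking $i$ lies alone on a rational tail. Splitting along this divisor and using Lemma 5.1 removes descendents inductively. ∎

We now pass to the pair $(R,E)$. Let $\mu=(\mu_1,\dots,\mu_\ell)$ be positive integers with $\ell\ge1$ and $|\mu|\le m$. Consider connected relative maps with contact orders $(\mu,1^{m-|\mu|})$. Put insertions $\gamma_1,\dots,\gamma_n$ at the interior markings, and $\delta_1,\dots,\delta_\ell\in H^*(E)$ at the first $\ell$ contact points. Push forward to $\overline M_{g,n+\ell}$, forgetting the other contact points. Call the resulting degree $m$ series $Y_{g,m}(\gamma\mid\mu,\delta)$.

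**Proposition 5.3.** Every series $Y_{g,m}(\gamma\mid\mu,\delta)$ is good.

*Proof.* We use lexicographic induction on $(m,g,n,\ell)$. Let $i:E\to R$ be the inclusion. The absolute degree $m$ series with insertions
$$\gamma_1,\dots,\gamma_n,\ \tau_{\mu_1-1}(i_*\delta_1),\dots,\tau_{\mu_\ell-1}(i_*\delta_\ell)$$
is good by Lemma 5.1 and Proposition 5.2. (It is zero if some $\delta_j$ is odd.)

Apply (D) to the deformation to the normal cone, $R\rightsquigarrow R\cup_E(\mathbb P^1\times E)$. Lift $W$ and the $\gamma_i$ by pullback from $R$. Lift $i_*\delta_j$ by pushforward from the proper transform of $E\times\mathbb A^1$. This lift restricts to zero on $R$ and to $[0]\times\delta_j$ on $\mathbb P^1\times E$.

The series at vertices over $\mathbb P^1\times E$ are good by (C). So, by induction, a graph gives a good contribution unless it has a single vertex over $R$, of degree $m$ and genus $g$, carrying all of $\gamma_1,\dots,\gamma_n$.

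In that case every other vertex has genus 0 and a single edge, of some weight $a$. It carries a subset $I$ of the last $\ell$ markings. Its moduli space is $\overline M_{0,I}(\mathbb P^1/\infty,(a))\times E$, where the first factor has virtual dimension $a-1+|I|$. There are two cases.

- If $I=\emptyset$, the vertex is contracted by stabilization and contributes only when $a=1$. It gives a forgotten contact point with insertion 1.
- If $I\neq\emptyset$, it gives a contact point with insertion $\pm\prod_{j\in I}\delta_j$, together with a tautological class on $\overline M_{0,|I|+1}$ that is independent of $q$.

The contribution is therefore obtained by gluing from a series $Y_{g,m}(\gamma\mid\mu',\delta')$ with insertions of the same total weight. The length of $\mu'$ is the number of nonempty sets $I$. If this is less than $\ell$, the contribution is good by induction.

Otherwise every nonempty $I$ is a singleton $\{j\}$, and dimension forces $a=\mu_j$. Since $\langle\tau_{a-1}(\mathrm{pt})\mid(a)\rangle\ne0$, these graphs contribute a nonzero rational multiple of $Y_{g,m}(\gamma\mid\mu,\delta)$. Hence this series is good too. ∎

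## 6. A reduced degeneration formula

Consider the lattice
$$L=\{(\beta',\beta'')\in H^2(R,\mathbb Z)^{\oplus2}:F\cdot\beta'=F\cdot\beta''\}\big/\mathbb Z(F,-F).$$
Put $m=F\cdot\beta'$ and $d=W\cdot\beta'+W\cdot\beta''$. Let $\alpha=(\alpha',\alpha'')\in\Lambda^{\oplus 2}$ be the orthogonal projection of $(\beta',\beta'')$. These coordinates identify $L$ with $\mathbb Z^2\oplus\Lambda^{\oplus2}$, and the element $\mathsf b=(m,d,\alpha)$ has square $2md+\alpha^2$.

Fix $g,n,c,e$ and $A$ as in §4. On $R$, take the corresponding insertions $\gamma=(1^{n-c-e},F^c,\mathsf p^e)$.

For $m>0$, let $\mathcal G(\mathsf b)$ be the set of graphs in (D) for $R\cup_ER$ with total genus $g$ and total class $\mathsf b$. Let $\mathrm{ev}'_j,\mathrm{ev}''_j:M_\Gamma\to E$ be the two evaluations at edge $j$. Define
$$G_\Gamma=\rho_*\Big(\prod_i\mathrm{ev}_i^*\gamma_i\cdot\prod_{j=2}^{\ell}(\mathrm{ev}'_j,\mathrm{ev}''_j)^*[\Delta_E]\cap[M_\Gamma]^{\rm vir}\Big)\in H^*(\overline M_{g,n}).$$
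Here $\rho$ glues the domain curves along all $\ell$ edges and stabilizes. No matching condition is imposed at the first edge.

**Theorem 6.1.** Let $\mathsf b=(m,d,\alpha)$ with $m>0$, $\epsilon\cdot\alpha'\ne0$ and $\epsilon\cdot\alpha''\neq0$. Then
$$m^{c-2}\sum_{\nu\in(\mathbb Z/m)^2}A\Big(md+\frac{\alpha^2}2,\ \gcd(m,d,\alpha,\nu)\Big)=2^{-c-e}\sum_{\Gamma\in\mathcal G(\mathsf b)}\frac{\mu_1\cdots\mu_\ell}{\ell!\,\mu_1^2}\,G_\Gamma .$$

*Proof.* We construct a degeneration depending on an auxiliary parameter $u$. We then compute its family Gromov–Witten class on the singular fibres and on the nearby smooth fibres.

**Step 1. The family.** Write $E=\{f=0\}\subset\mathbb P^2$, with a flex as origin. Choose distinct points $p_1,\dots,p_9\in E$ with sum zero. For $u$ in a suitable dense open set $T\subset E$, the points
$$p_1+u,\quad p_2-u,\quad p_3,\ \dots,\ p_9$$
are distinct and are cut out by a cubic $f_u$ that depends regularly on $u$. Let $R_u$ be the blow-up of these points. The marked pair $(R_u,E)$ is deformation equivalent to $(R,E)$.

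Fix $v\in T$, to be chosen below, and set
$$\mathcal X=\{z_1z_2=sz_0^2,\quad z_0f+z_1f_u+z_2f_v=0\}\subset\mathbb P^2_z\times\mathbb P^2\times T\times\mathbb A^1_s .$$
The fibre over $(u,0)$ is $R_u\cup_ER_v$. Near the double curve, $\mathcal X$ is smooth over the space with coordinates $(z_1,z_2,u)$, and $s=z_1z_2$. So over a Zariski neighbourhood of $T\times\{0\}$ we have a family $\pi$ of simple degenerations. Its fibres with $s\ne0$ are smooth $(2,3)$ hypersurfaces in $\mathbb P^1\times\mathbb P^2$, hence K3 surfaces.

Let $H_1,H_2$ be the two hyperplane classes. We use the insertions $1$, $H_1/2$ and $H_1H_2/6$ at the three types of markings. On a smooth fibre they restrict to $1$, the class $F_S$ of a genus one fibre, and $\mathsf p$. On each component of a singular fibre they restrict to $1$, $F/2$ and $\mathsf p/2$.

Restriction of line bundles defines a homomorphism
$$\chi_u:L\to\operatorname{Pic}^0(E)=E,\qquad(\beta',\beta'')\mapsto\beta'|_E-\beta''|_E .$$
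Put $k=\epsilon\cdot\alpha'$. Then
$$\chi(u):=\chi_u(\mathsf b)=-ku+(\epsilon\cdot\alpha'')v+\text{const}.$$
This extends to an étale map $\chi:E\to E$ of degree $k^2$. Since $\epsilon\cdot\alpha''\ne0$, we can choose $v$ so that all $k^2$ zeros of $\chi$ lie in $T$.

Write $\mathsf b=r\mathsf b_0$ with $\mathsf b_0$ primitive. We have $\chi_u(\mathsf b_0)=-(k/r)u+\text{const}$. Hence:

$(*)$ As $u_0$ runs through the zeros of $\chi$, the point $\chi_{u_0}(\mathsf b_0)$ takes each value in $E[r]$ exactly $(k/r)^2$ times.

**Step 2. The singular fibres.** For $\Gamma\in\mathcal G(\mathsf b)$, let $u:\mathcal M_\Gamma\to T$ be the proper family of the spaces $M_\Gamma$. At every point of $\mathcal M_\Gamma$,
$$\sum_j\mu_j(\mathrm{ev}'_j-\mathrm{ev}''_j)=\chi(u).\tag{5}$$
Indeed, the contact divisor of a relative map of class $\beta'$ lies in the linear system of $\beta'|_E$. This also holds for expanded targets, because $F|_E$ is trivial and a curve in $\mathbb P^1\times E$ cuts linearly equivalent divisors on $0\times E$ and $\infty\times E$.

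Let $\mathcal M'\subset\mathcal M_\Gamma$ be the locus where $\mathrm{ev}'_j=\mathrm{ev}''_j$ for all $j\ge2$. Let $Z$ be the Borel–Moore class on $\mathcal M'$ obtained from the virtual class by refined pullback along these $\ell-1$ diagonals and capping with the insertions. Put $\delta=\mathrm{ev}'_1-\mathrm{ev}''_1:\mathcal M'\to E$. By (5), $\mu_1\delta=\chi\circ u$.

The open set $E^\circ=E\setminus\chi(E\setminus T)$ contains $0$, and $\chi\circ u$ is proper over it. So $\delta$ is proper over the connected open set $[\mu_1]^{-1}(E^\circ)$, which contains $E[\mu_1]$. The class
$$Z_y=\rho_*(\delta^*[y]\cap Z)$$
is therefore independent of $y\in E[\mu_1]$. Summing over these $y$ gives
$$\mu_1^2Z_0=\rho_*\big((\chi\circ u)^*[0]\cap Z\big)=\sum_{\chi(u_0)=0}\rho_*(u_0^!Z)=k^2\,2^{-c-e}G_\Gamma.$$

The term of $\Gamma$ in (D) is $\frac{\mu_1\cdots\mu_\ell}{\ell!}Z_0$. So the total contribution of the class $\mathsf b$ at $s=0$ is $k^2$ times the right side of the theorem. By (5), it is supported over the zeros of $\chi$.

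**Step 3. Curve classes on nearby fibres.** Fix a zero $u_0$ of $\chi$. Let $X_0$ be the fibre over $(u_0,0)$, and let $U$ be a small bidisc around this point. Then $\mathcal X_U$ retracts onto $X_0$.

Let $\xi\in H^2(\mathcal X_U,\mathbb Z)$ be the class of the component of $\{s=0\}$ with fibres $R_v$. It restricts to $(F,-F)$, so it is primitive. Put $H=H^2(X_0,\mathbb Z)/\mathbb Z\xi$ and $N=H^1(E,\mathbb Z)$. The Mayer–Vietoris sequences give an exact sequence
$$0\to N\to H\to L\to0$$
and an embedding $L\subset H_2(X_0,\mathbb Z)$.

Let $S$ be a smooth fibre over $U$. The collapsing map $S\to X_0$ is a homeomorphism away from $E$ and an oriented circle bundle over $E$. Its Leray sequence contains
$$H^0(E,\mathbb Z)\to H^2(X_0,\mathbb Z)\to H^2(S,\mathbb Z)\to H^1(E,\mathbb Z).$$
The kernel of the middle map is cyclic and contains $\xi$, so it equals $\mathbb Z\xi$. The cokernel is torsion free. Thus $H$ is a primitive sublattice of $H^2(S,\mathbb Z)$ of rank 20, and its intersection form is pulled back from $L$. In particular $H\subset N^\perp$, and equality holds by rank.

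A class on $S$ that pushes forward to $\mathsf b\in H_2(X_0,\mathbb Z)$ is orthogonal to $N$. So, by the projection formula, these classes are exactly the lifts of $\mathsf b$ to $H$.

**Step 4. Which lift is algebraic.** The sheaf $R^2\pi_*\mathcal O$ is a line bundle and commutes with base change. Over $s=0$, Mayer–Vietoris identifies it with the constant bundle $H^1(E,\mathcal O)\cong\mathbb C$. Extend this trivialization over $U$.

The map $\mathbb Z\to\mathcal O$ assigns to each $\lambda\in H$ a holomorphic function $\varpi_\lambda$ on $U$, additive in $\lambda$. This is well defined because $\xi$ is the class of a line bundle. For $s\ne0$, the zero scheme of $\varpi_\lambda$ is the Noether–Lefschetz locus of $\lambda$.

For $s=0$, the group $N$ maps to the period lattice of $E$. If $\bar\lambda\in L$ is the image of $\lambda$, then
$$\varpi_\lambda(u,0)\bmod N=\pm\chi_u(\bar\lambda)\quad\text{in } H^1(E,\mathcal O)/N=E,\tag{6}$$
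with a universal sign. To see this, represent $\lambda$ by holomorphic line bundles on the two components, glued along $E$ by a $C^\infty$ isomorphism $\phi$. Both sides are represented, up to sign, by the $(0,1)$-form $\frac1{2\pi i}\phi^{-1}\bar\partial\phi$.

Choose a lift $\lambda_0$ of $\mathsf b_0$. Since $\chi(u_0)=0$, there is a unique $\nu\in N$ such that $\lambda=r\lambda_0-\nu$ satisfies $\varpi_\lambda(u_0,0)=0$. Then
$$\lambda^2=\mathsf b^2,\qquad\lambda\cdot F_S=m,\qquad\operatorname{div}\lambda=\gcd(r,\nu),\qquad\nu/r=\pm\chi_{u_0}(\mathsf b_0)\in E[r].\tag{7}$$

Shrink $U$ so that $|\varpi_\lambda|$ is smaller than $|\varpi_{\nu'}|$ on $U$ for every nonzero $\nu'\in N$. This is possible because $N$ maps to a lattice in $\mathbb C$ that varies continuously. Then no other lift of $\mathsf b$ is algebraic on a fibre over $U$.

By (6), $\varpi_\lambda(u,0)$ has a simple zero at $u_0$. After shrinking $U$ again, $\{\varpi_\lambda=0\}$ is a graph over the $s$-disc, transverse to each slice $s=\text{const}$.

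**Step 5. Conservation of number.** Over $U$, the stable maps of class $\mathsf b\in H_2(\mathcal X_U,\mathbb Z)$ form an open and closed part of the moduli space. By (5) and Step 4, this part lies over the graph $\{\varpi_\lambda=0\}$. It is therefore proper over the $s$-disc, and its contribution to $H^*(\overline M_{g,n})$ is independent of $s$.

For $s\ne0$, (K3) and (7) show that this contribution is
$$m^cA\big(\mathsf b^2/2,\gcd(r,\nu)\big).$$
Here we use that $\lambda$ is effective when its primitive part has square at least $-2$, by Riemann–Roch and $\lambda\cdot F_S>0$. In the remaining case both the contribution and $A$ vanish.

Now sum over $u_0$, using $(*)$ and (7). The total is
$$\frac{k^2}{r^2}\sum_{\nu\in N/rN}m^cA\big(\mathsf b^2/2,\gcd(r,\nu)\big).$$
Since $r=\gcd(m,d,\alpha)$ divides $m$, this is $k^2$ times the left side of the theorem. Comparing with Step 2 completes the proof. ∎

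*Example.* As a check, take the numerical analogue with $g=n=0$. Let $\beta'=\beta''$ be the class of a line through the first blown-up point. Then $\mathsf b$ is primitive of square 0, so the left side is the Yau–Zaslow number 24. On the right, the four tangent lines on each side contribute $\frac12\cdot4\cdot4=8$. The eight reducible members of the pencil on either side contribute 16 in total.

## 7. Proofs of the main results

### Theorems A and B

We verify the hypotheses of Proposition 4.2. Put
$$P(\alpha)=(\epsilon\cdot\alpha')^4(\epsilon\cdot\alpha'')^4,\qquad\theta(q)=\sum_{\alpha\in\Lambda^{\oplus2}}P(\alpha)q^{-\alpha^2/2},\qquad\kappa=2g+2e+4.$$
Then $\kappa>0$. Also $\theta\neq0$, since $P$ is nonnegative and not identically zero.

For any function $B(h,r)$ that vanishes for $h<-r^2$, define the Laurent series
$$\Phi_m[B]=\sum_{d\in\mathbb Z}\ \sum_{\alpha\in\Lambda^{\oplus2}}\ \sum_{\nu\in(\mathbb Z/m)^2}P(\alpha)\,B\Big(md+\frac{\alpha^2}2,\gcd(m,d,\alpha,\nu)\Big)\,q^d .$$

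**The series $\Phi_m[A]$ has weight $\kappa$.** Theorem 6.1 applies whenever $P(\alpha)\neq0$. Multiply it by $P(\alpha)q^d$ and sum over $d$ and $\alpha$.

On each side of a graph, the pairing with $\epsilon$ is the sum of the numbers $\epsilon\cdot\beta_v$ over the vertices on that side. By the divisor equation, the factor $P$ amounts to adding eight markings with insertion $\epsilon$ and then forgetting them.

So $\Phi_m[A]$ is a finite linear combination of series obtained by gluing those of Proposition 5.3. Only $\ell-1$ diagonals are inserted. By (2), each term has weight
$$\sum_v(2g_v-2)+2(\ell-1)+2e+8=\kappa .$$

In particular, $\Phi_1[A]=\theta(q)\sum_hA(h,1)q^h$ has tautological coefficients. Dividing by $\theta$ shows that every $A(h,1)$ is tautological.

**The predicted series has weight $\kappa$.** Let $A'(h,r)$ be the right side of (1). In its $k$-th summand substitute $d=kd_1$ and $\alpha=k\alpha_1$. Exactly $(m/k)^2$ elements $\nu$ are divisible by $k$, so
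$$\Phi_m[A']=\sum_{k\mid m}k^{2g-3+2e}\,k^8\,\frac{m^2}{k^2}\sum_{d_1,\alpha_1}P(\alpha_1)\,A\Big(\frac mkd_1+\frac{\alpha_1^2}2,1\Big)q^{kd_1}.$$
The total exponent of $k$ is $2g+2e+3=\kappa-1$. Therefore
$$\Phi_m[A']=m^2\,T_m\Phi_1[A],$$
with $T_m$ the Hecke operator of weight $\kappa$. By Lemma 3.2, $\Phi_m[A']$ has weight $\kappa$.

**Induction on divisibility.** Let $D=A-A'$. Clearly $D(h,1)=0$. Let $m\ge2$, and assume that $D(h,r)=0$ for all $r<m$ and all $h$.

Then only the terms with $\nu=0$, $m\mid d$ and $m\mid\alpha$ survive in $\Phi_m[D]$. Hence
$$\Phi_m[D]=m^8\,\theta(q^m)\sum_{j\in\mathbb Z}D(m^2j,m)\,q^{mj}.$$
This series has weight $\kappa\neq0$ and involves only powers of $q^m$. It vanishes by Lemma 3.1. Since $\theta\ne0$, we get $D(m^2j,m)=0$ for all $j$.

This proves (1). Theorems A and B follow from Proposition 4.2. ∎

### Corollary C

This deduction is standard; compare [OP2, §3]. We induct on $\sum a_i$. In the stable range we prove the formula for the descendent classes pushed forward to $\overline M_{g,n}$. The stable case with $\sum a_i=0$ is Theorem A.

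Suppose $(g,n)$ is stable and $a_1>0$. Let $T_j,T^j$ be dual homogeneous bases of $H^*(S)$. Comparing $\psi_1$ with $\rho^*\psi_1$ and using (K2) gives
$$\Omega_{g,\beta}(\tau_{a_1}(\gamma_1),\dots)=\psi_1\,\Omega_{g,\beta}(\tau_{a_1-1}(\gamma_1),\dots)+\sum_j\langle\tau_{a_1-1}(\gamma_1)\tau_0(T_j)\rangle_{0,\beta}\;\Omega^{\rm vir}_{g,0}(\tau_0(T^j),\dots).$$

The degree 0 virtual class on $\overline M_{g,n}\times S$ is $1$ for $g=0$, is $c_2(S)$ for $g=1$, and is zero for $g\ge2$. So the last factor is invariant under isometries. It vanishes unless $2g-2+\deg T^j+\sum_{i\ge2}\deg\gamma_i=0$, and in that case
$$-3+\deg\gamma_1+\deg T_j=2g-3+\sum_i\deg\gamma_i .$$
By induction, both terms on the right satisfy the multiple cover formula with the required exponent.

Finally, both sides of Corollary C satisfy the same divisor equation. Adding insertions of a divisor that pairs nontrivially with $\beta$ reduces the unstable cases to stable cases with the same $\sum a_i$ and to cases with smaller $\sum a_i$. ∎

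## References

[ABPZ] H. Argüz, P. Bousseau, R. Pandharipande, D. Zvonkine, *Gromov–Witten theory of complete intersections via nodal invariants*, J. Topol. 16 (2023).

[AF] D. Abramovich, B. Fantechi, *Orbifold techniques in degeneration formulas*, Ann. Sc. Norm. Super. Pisa 16 (2016).

[Ba] A. Bayer, *Semisimple quantum cohomology and blow-ups*, Int. Math. Res. Not. (2004).

[BB] Y. Bae, T.-H. Buelles, *Curves on K3 surfaces in divisibility two*, Forum Math. Sigma 9 (2021).

[BC] T. Blomme, F. Carocci, *Multiple cover formulas for abelian surfaces via correlated invariants*, arXiv:2512.08357.

[BCU] T. Blomme, F. Carocci, A. Urundolil Kumaran, *A correlated refinement of the double double ramification cycle*, arXiv:2606.11154.

[BL] J. Bryan, N. C. Leung, *The enumerative geometry of K3 surfaces and modular forms*, J. Amer. Math. Soc. 13 (2000).

[Bu] T.-H. Buelles, *Gromov–Witten classes of K3 surfaces*, arXiv:1912.00389.

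[FP] C. Faber, R. Pandharipande, *Relative maps and tautological classes*, J. Eur. Math. Soc. 7 (2005).

[J] F. Janda, *Gromov–Witten theory of target curves and the tautological ring*, Michigan Math. J. 66 (2017).

[KMPS] A. Klemm, D. Maulik, R. Pandharipande, E. Scheidegger, *Noether–Lefschetz theory and the Yau–Zaslow conjecture*, J. Amer. Math. Soc. 23 (2010).

[KT] M. Kool, R. Thomas, *Reduced classes and curve counting on surfaces I: theory*, Algebr. Geom. 1 (2014).

[KZ] M. Kaneko, D. Zagier, *A generalized Jacobi theta function and quasimodular forms*, in *The moduli space of curves*, Birkhäuser (1995).

[Li] J. Li, *A degeneration formula of GW-invariants*, J. Differential Geom. 60 (2002).

[LQ] Y.-P. Lee, F. Qu, *A product formula for log Gromov–Witten invariants*, J. Math. Soc. Japan 70 (2018).

[MP1] D. Maulik, R. Pandharipande, *A topological view of Gromov–Witten theory*, Topology 45 (2006).

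[MP2] D. Maulik, R. Pandharipande, *Gromov–Witten theory and Noether–Lefschetz theory*, in *A celebration of algebraic geometry*, Clay Math. Proc. 18 (2013).

[MPT] D. Maulik, R. Pandharipande, R. Thomas, *Curves on K3 surfaces and modular forms*, J. Topol. 3 (2010).

[MRS] T. Milanov, Y. Ruan, Y. Shen, *Gromov–Witten theory and cycle-valued modular forms*, J. Reine Angew. Math. 735 (2018).

[O] G. Oberdieck, *Curve counting on the Enriques surface and the Klemm–Mariño formula*, arXiv preprint (May 2023).

[OkP] A. Okounkov, R. Pandharipande, *Gromov–Witten theory, Hurwitz theory, and completed cycles*, Ann. of Math. 163 (2006).

[OP1] G. Oberdieck, R. Pandharipande, *Curve counting on $K3\times E$, the Igusa cusp form $\chi_{10}$, and descendent integration*, in *K3 surfaces and their moduli*, Birkhäuser (2016).

[OP2] G. Oberdieck, R. Pandharipande, *The multiple cover formula for K3 and abelian surfaces*, arXiv:2605.30008.

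[OPx1] G. Oberdieck, A. Pixton, *Holomorphic anomaly equations and the Igusa cusp form conjecture*, Invent. Math. 213 (2018).

[OPx2] G. Oberdieck, A. Pixton, *Gromov–Witten theory of elliptic fibrations: Jacobi forms and holomorphic anomaly equations*, Geom. Topol. 23 (2019).

[PT] R. Pandharipande, R. Thomas, *The Katz–Klemm–Vafa conjecture for K3 surfaces*, Forum Math. Pi 4 (2016).

[T] C. Teleman, *The structure of 2D semi-simple field theories*, Invent. Math. 188 (2012).
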